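# Deterministic sparse Fourier transforms in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stable deterministic algorithms for the $k$-sparse discrete Fourier transform of length $N$ have needed $k^2\,\mathrm{polylog}\,N$ samples and time. For every $N$ we construct an explicit set of $k^{1+o(1)}\mathrm{polylog}\,N$ sample positions that works for all signals. From these samples, a deterministic algorithm achieves the $\ell_1/\ell_1$ guarantee in time $k^{1+o(1)}\mathrm{polylog}\,N$, and the $\ell_2/\ell_1$ guarantee in time $k^{3/2+o(1)}\mathrm{polylog}\,N$. The main tool is a short explicit list of small moduli that separates most elements of every set of $k$ integers in a given range.

## 1. Introduction

Write $e(\theta)=e^{2\pi i\theta}$. A signal on $\mathbb Z_N$ has the expansion
$$x_t=\sum_{\xi\in\mathbb Z_N}c_\xi\,e(\xi t/N).$$
Let $\sigma_k(c)_p$ be the $\ell_p$ distance from $c$ to the nearest $k$-sparse vector. The sparse Fourier transform problem is to approximate $c$, with error controlled by this distance, from few entries of $x$ and in little time.

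### Previous results

Randomized algorithms take time $k\,\mathrm{polylog}\,N$ for each fixed signal [8]. A random set of $k\,\mathrm{polylog}\,N$ positions works for all signals at once [3, 9], but it is not explicit and its known decoders take time $\mathrm{poly}(N)$. Prony's method is deterministic but unstable.

The best stable deterministic algorithms are quadratic in $k$. Factors $\mathrm{polylog}\,N$ are omitted in the table.

| Algorithm | Guarantee | Samples | Time |
|---|---|---|---|
| Iwen [10], with off-grid samples | $\ell_2/\ell_1$ | $k^2$ | $k^2$ |
| Merhi, Zhang, Iwen, Christlieb [13] | $\ell_2/\ell_1$ | $k^2$ | $k^2$ |
| Li, Nakos [12] | $\ell_\infty/\ell_1$ | $k^2$ | $k^2$ |
| **This paper** | $\ell_1/\ell_1$ | $k^{1+o(1)}$ | $k^{1+o(1)}$ |
| **This paper** | $\ell_2/\ell_1$ | $k^{1+o(1)}$ | $k^{3/2+o(1)}$ |

The stronger $\ell_\infty/\ell_1$ guarantee requires quadratically many samples. For the other two, reducing the quadratic dependence is a recognized open problem [4, 12].

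Cheraghchi and Indyk [4] solved its analogue for the Walsh–Hadamard transform. They obtain $\ell_1/\ell_1$ recovery in time $k^{1+\alpha}\mathrm{polylog}\,N$ for every fixed $\alpha>0$. Their method uses $\mathbb F_2$-linear condensers and, as noted in [12], does not extend to $\mathbb Z_N$.

Both [12] and [13] link subquadratic $\ell_2/\ell_1$ recovery to the hard problem of constructing explicit restricted isometries, on which see [2, 18]. Our proof does not need a restricted isometry.

### New results

Throughout, $Q$ denotes a quantity bounded by
$$2^{O((\log k)^{2/3}(\log\log k)^2)}\,(\log N)^{O(1)}=k^{o(1)}\,\mathrm{polylog}\,N .$$
Its value may change between occurrences.

**Theorem 1.** Fix $0<\varepsilon\le1$. For all $4\le k\le N$ one can construct deterministically, in time $kQ$, a set $\Omega\subseteq\mathbb Z_N$ of size at most $kQ$ with the following property.

For each $p\in[1,2]$ and $\delta\in(0,1/2]$, there is a deterministic algorithm that reads $x$ only on $\Omega$ and runs in time $k^{2-1/p}\,Q\,\log^{O(1)}(1/\delta)$. For every $x$ it returns a $k$-sparse $z$ with
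$$\|c-z\|_p\le(1+\varepsilon)\,\sigma_k(c)_p+\varepsilon\,k^{1/p-1}\sigma_k(c)_1+\delta\|c\|_1 .$$

With $\delta=N^{-O(1)}$, the last term plays the role of the customary polynomial bound on the signal-to-noise ratio. The exponent of $k$ is optimal for the number of samples, and also for the time when $p=1$. We do not obtain almost-linear time for $p=2$.

**Corollary 2.** For $2\le k\le N/2$ there is an explicit set $\Omega$ of at most $kQ$ positions such that:

1. A $2k$-sparse $z$ with $\|c-z\|_2\le\sigma_k(c)_1/\sqrt k+\delta\|c\|_1$ is computable from $x|_\Omega$ in time $k^{3/2}Q\log^{O(1)}(1/\delta)$.
2. Every signal that vanishes on $\Omega$ satisfies $\|c\|_2\le\|c\|_1/\sqrt k$.

*Proof.* Apply Theorem 1 with sparsity $2k$, $p=2$ and $\varepsilon=1/4$, and use the standard bound $\sigma_{2k}(c)_2\le\sigma_k(c)_1/(2\sqrt k)$. If $x|_\Omega=0$, the output is the same as for the zero signal, namely $z=0$. Now let $\delta\to0$. ∎

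### Method and credit

Our use of product grids follows the approach of Choi, Iwen and Volkmer [5] to functions of many variables. They sample on fixed product grids and sieve partial index vectors one coordinate at a time. They also show that an identification step may miss a small share of each residual, because an outer iteration repairs the loss. Their grids are random and of size at least cubic in $k$, and they do not consider the quadratic barrier.

Our index is a single frequency, whose "coordinates" are its residues modulo small primes. A partial index is then a residue modulo a product of primes.

We choose the subsets of coordinates by a Nisan–Wigderson design [14]. The analysis adapts the extractor and condenser arguments of [15, 16, 17] to the Chinese remainder code. The repeated shrinking of the universe follows Ta-Shma, Umans and Zuckerman [16]. Linear interpolation lets us compose these reductions using only entries of $x$.

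The use of expansion for sparse recovery comes from [1, 4], two-level hashing at many scales from [7], and aliasing modulo primes from [10].

### Conventions

Logarithms are to base 2, and constants may depend on $\varepsilon$. As is usual for this problem, real arithmetic, comparisons, elementary functions and operations on $O(\log N)$-bit integers have unit cost. Probability appears only in the analysis: the algorithm uses every entry of every list.

Let
$$\kappa=\max\{\lceil\log(k+\log N)\rceil,\ \kappa_0\},$$
where $\kappa_0$ is a sufficiently large integer depending on $\varepsilon$. Then $\log Q=O(\kappa)$ and $2^{O(\kappa^{2/3}\log^2\kappa)}\le Q$. To see the latter when $k<\log N$, note that then $2^{O(\kappa)}=\mathrm{polylog}\,N$.

## 2. Separating integers with few moduli

An element of $S\subset\mathbb Z$ is *isolated modulo $M$* if no other element of $S$ is congruent to it.

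A list of positive integers, with repetitions allowed, is **$(n,K,\beta)$-isolating** if the following holds. For every $S\subseteq\mathbb Z\cap[-2^n,2^n]$ with $|S|\le K$, a uniformly random modulus from the list leaves at most $\beta|S|$ elements non-isolated in expectation. We always assume $0<\beta<1$.

We use the following result.

**Weak designs** (Raz, Reingold and Vadhan [15]). For all $\ell,m\ge1$ one can construct, in time $\mathrm{poly}(m,d)$, sets $U_1,\dots,U_m\subseteq\{1,\dots,d\}$ of size $\ell$ such that
$$\sum_{j<i}2^{|U_i\cap U_j|}\le\rho m\qquad\text{for all }i.$$
One may take either (a) any $\rho>1$ and $d=\ell\lceil\ell/\ln\rho\rceil$, or (b) $\rho=1$ and $d=O(\ell^2\log(2m))$.

Label the first $2^\ell$ primes as $q(b)$, for $b\in\{0,1\}^\ell$. All of them are at most $P=2\ell2^\ell$. For $y\in\{0,1\}^d$ define
$$D_i(y)=\operatorname{lcm}\{q(y|_{U_j}):j\le i\},$$
$$F_i(y)=\operatorname{lcm}\{q(y'|_{U_j}):j<i,\ y'=y\text{ outside }U_i\}.$$
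An empty lcm is 1. The number $F_i(y)$ depends only on $y$ outside $U_i$, and
$$D_{i-1}(y)\mid F_i(y),\qquad F_i(y)\le P^{\rho m}.\tag{1}$$

Let $S$ be a finite nonempty set of integers whose nonzero differences each have at most $\lambda2^\ell$ prime factors. Choose $\nu\in S$ and $y$ uniformly and independently. Let $S_i$ and $C_i$ be the sets of elements of $S$ congruent to $\nu$ modulo $D_i(y)$ and $F_i(y)$, respectively.

The sets $S=S_0\supseteq S_1\supseteq\cdots$ form the sieve. Given $\theta>0$, say that step $i$ *stalls* if $|S_i|>\theta|S_{i-1}|$.

**Lemma 3.** Conditional on $y$ outside $U_i$ and on $C_i=C$, step $i$ stalls with probability at most $\sqrt{(1/|C|+\lambda)/\theta}$.

*Proof.* Under this conditioning, $\nu$ is uniform in $C$, and $b=y|_{U_i}$ is uniform and independent of $\nu$.

Fix $b$. By (1), the set $S_{i-1}$ is the same for all $\nu\in C$. At most $1/\theta$ residue classes modulo $q(b)$ contain more than a $\theta$ fraction of it. The step stalls exactly when $\nu$ lies in one of these classes.

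Let $\chi_b$ be the probability that two independent uniform elements of $C$ are congruent modulo $q(b)$. By Cauchy–Schwarz, the stalling probability for this $b$ is at most $\sqrt{\chi_b/\theta}$. The hypothesis on differences gives $\mathbb E_b\chi_b\le1/|C|+\lambda$. Jensen's inequality finishes the proof. ∎

The first application shrinks the universe.

**Lemma 4.** Let $n_*=(C_0\log(2K)/\beta)^8$, where $C_0$ is a large absolute constant. If $n\ge n_*$, one can construct in time $\mathrm{poly}(n)$ an $(n,K,\beta)$-isolating list of at most $n^7$ moduli, each at most $2^{\sqrt n/2}$.

*Proof.* Take
$$\ell=\lceil\log(8n)\rceil,\qquad m=\lceil100\log(2K)/\beta\rceil\le n^{1/8},\qquad\rho=2^{\ell/4}.$$
Design (a) then has $d=6\ell$. The list consists of $F_i(y)$ for all pairs $(i,y)$. Its length is at most $m(16n)^6\le n^7$. By (1), $\log F_i(y)=O(n^{3/8}\log n)\le\sqrt n/2$.

A nonzero difference has at most $n+1\le2^\ell/4$ prime factors. So Lemma 3 applies with $\lambda=1/4$ and $\theta=0.9$. Given $|C_i|\ge2$, step $i$ stalls with probability at most $\sqrt{0.75/0.9}<0.92$.

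Since $1\le|S_i|\le K$, at most $7\log K$ steps do not stall. Hence
$$0.08\sum_{i=1}^m\Pr[|C_i|\ge2]\le7\log K.$$
The average over $i$ of $\Pr[|C_i|\ge2]$ is therefore at most $\beta$, which is the isolating property. ∎

The second application gives moduli of almost optimal size once the universe is small.

**Lemma 5.** Suppose that $\log K=O(\kappa)$, that $n\ge\log(2K)$, and that $n,1/\beta\le2^{O(\log^2\kappa)}$. One can construct in time $Q$ an $(n,K,\beta)$-isolating list of at most $Q$ moduli, each at most $KQ$.

*Proof.* Take $\ell=\lceil\kappa^{1/3}\rceil$, $m=\max\{0,\lfloor\log_PK\rfloor-1\}$ and design (b). If $m=0$, no design is needed. Note that $K<P^{m+2}$ and $m\le(\log K)/\ell\le n$.

For the analysis, replace the given nonempty set $S$ by the union of $\lceil K/|S|\rceil$ translates of it by consecutive multiples of $\lceil2^{n+2}\rceil$. For any modulus, this can only increase the fraction of non-isolated elements. Now $K\le|S|<2K$, and each nonzero difference has at most $n+3+\log K\le4n$ prime factors.

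Put $\lambda=4n/2^\ell$ and $\theta=8\lambda n^2/\beta^2$. For fixed $y$, the mean of $1/|C_i|$ is the number of classes modulo $F_i(y)$ that meet $S$, divided by $|S|$. So for $1\le i\le m$,
$$\mathbb E\,\frac1{|C_i|}\le\frac{P^m}{K}\le\frac1P\le\lambda .$$
By Lemma 3 and Jensen's inequality, each step stalls with probability at most $\sqrt{2\lambda/\theta}=\beta/(2n)$. With probability at least $1-\beta/2$ no step stalls, and then
$$|S_m|\le2K\theta^m\le2P^2(P\theta)^m=2P^2\,(64\ell n^3/\beta^2)^m=:W.$$
We have $\log W=O(\ell+(\kappa/\ell)\log^2\kappa)$, so $W\le Q$.

The list consists of all products $qD_m(y)$, where $q$ is one of the first $\lceil8nW/\beta\rceil$ primes. If $|S_m|\le W$, at most $4nW$ primes divide a difference between $\nu$ and another element of $S_m$. So $\nu$ is non-isolated with total probability at most $\beta$.

Finally, $2^d=2^{O(\kappa^{2/3}\log\kappa)}\le Q$, $q\le Q$ and $D_m(y)\le P^m\le K$. ∎

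## 3. Hashing frequencies from samples

### 3.1 Changing the modulus

Our moduli need not divide $N$, so we cannot alias directly. Define
$$w_M(\nu)=\left(\frac{\sin(\pi\nu/M)}{\pi\nu/M}\right)^2,\qquad w_M(0)=1.$$

**Lemma 6.** For integers $\eta,j$ and $0\le\theta<1$,
$$(1-\theta)\,e\Big(\frac{\eta j}M\Big)+\theta\,e\Big(\frac{\eta(j+1)}M\Big)=\sum_{\nu\equiv\eta\ (\mathrm{mod}\ M)}w_M(\nu)\,e\Big(\frac{\nu(j+\theta)}M\Big).$$

*Proof.* As a function of $a=j+\theta$, the left side is $\sum_{l\in\mathbb Z}e(\eta l/M)\Lambda(a-l)$, where $\Lambda(a)=\max(0,1-|a|)$. This function is continuous and $M$-periodic. Its $\nu$-th Fourier coefficient is $\widehat\Lambda(\nu/M)=w_M(\nu)$ if $\nu\equiv\eta$, and is zero otherwise. The Fourier series converges absolutely, so it converges to the function. ∎

Taking $j=\theta=0$ shows that $w_M$ is a probability distribution on the *lifts* $\nu\equiv\eta$ of each residue $\eta$. The *main lift*, the one in $(-M/2,M/2]$, has probability at least $4/\pi^2>1/3$. For $J\ge1$,
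$$\Pr[|\nu|>JM]\le\frac2{\pi^2}\sum_{j\ge0}(J+j)^{-2}\le\frac1J.\tag{2}$$

A **chain** is a sequence of positive integers $h=(M_0,\dots,M_r)$ with $M_0=N$. It defines a random path from each $\eta\in\mathbb Z_N$. At step $i$, lift the current residue using $w_{M_{i-1}}$ and reduce the lift modulo $M_i$.

Let $A_h(b,\eta)$ be the probability that this path ends in the *bucket* $b\in\mathbb Z_{M_r}$. Let $h(\eta)$ be the bucket reached by always taking the main lift.

Sample positions move in the opposite direction. Start at an integer $a_r=a$. Given $a_i$, write $a_iM_{i-1}/M_i=j+\theta$ with $j\in\mathbb Z$ and $0\le\theta<1$. Let $a_{i-1}$ be $j$ or $j+1$, with probabilities $1-\theta$ and $\theta$. The law $\phi_{h,a}$ of $a_0$ is supported on at most $2^r$ integers. Applying Lemma 6 once per step gives
$$\sum_j\phi_{h,a}(j)\,e(\eta j/N)=\sum_bA_h(b,\eta)\,e(ab/M_r).\tag{3}$$
Let $\Omega_h$ be the union of the supports of $\phi_{h,a}$ for $0\le a<M_r$.

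### 3.2 Chains with little interference

Set
$$R=\lceil\log\kappa\rceil+2,\qquad\mu=3^{-R-1},\qquad\gamma=\mu/\kappa^2,$$
$$\zeta=\gamma/25,\qquad J=\lceil R/\zeta\rceil,\qquad\Delta=(2J+1)^R.$$
Then $1/\mu$, $1/\gamma$ and $J$ are $\kappa^{O(1)}$, and $\Delta=2^{O(\log^2\kappa)}$.

Call a path *short* if its $i$-th lift has absolute value at most $JM_{i-1}$ for every $i$. If $r\le R$, each frequency has at most $\Delta$ short paths. By (2), their total probability is at least $1-\zeta$.

For $v\in\mathbb C^{\mathbb Z_N}$, the *interference* at $\xi$ is
$$I_h(\xi)=\sum_{\eta\ne\xi}A_h(h(\xi),\eta)\,|v_\eta|.$$

**Proposition 7.** For each integer $1\le s\le2k$ one can construct in time $Q$ a list $\mathcal H_s$ of at most $Q$ chains, each with $r\le R$ and $M_r\le sQ$, with the following property. For every $v$, all but at most $s-1$ frequencies $\xi$ satisfy
$$\Pr_{h\in\mathcal H_s}\big[I_h(\xi)>\gamma\|v\|_1/s\big]\le\tfrac14.\tag{4}$$

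*Proof.* **Construction.** Put $K=2s\Delta$ and $\beta=\zeta/(R\Delta)$. The threshold $n_*$ of Lemma 4 is then $2^{O(\log^2\kappa)}$.

Let $n_1=\log(JN)$ and $n_{i+1}=\sqrt{n_i}$. Let $r$ be the first index with $n_r<n_*$. Since $n_1\le2^{2\kappa}$ and $n_*\ge4$, we have $r\le R$.

For $i<r$, choose $M_i$ from the $(n_i,K,\beta)$-isolating list of Lemma 4. Choose $M_r$ from the $(n_*,K,\beta)$-isolating list of Lemma 5. Let $\mathcal H_s$ consist of all combinations of these choices. There are at most $n_1^{14}Q\le Q$ of them.

We have $JM_{i-1}\le2^{n_i}$ for all $i\le r$. For $i=1$ this holds by definition. For $i\ge2$ it follows from $M_{i-1}\le2^{n_i/2}$ and $n_i\ge\sqrt{n_*}\ge2\log J$.

**Few collisions.** Let $\Gamma_i(\xi)$ be the set of residues reached after $i$ steps by short paths from $\xi$. Fix a set $T$ of at most $2s$ frequencies. Say that $\xi\in T$ *collides in $T$* if $\Gamma_r(\xi)$ meets $\Gamma_r(\eta)$ for some other $\eta\in T$. We claim that
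$$\mathbb E_h\,\#\{\xi\in T:\xi\text{ collides in }T\}\le2s\zeta.\tag{5}$$

Let $L_i$ be the set of $i$-th lifts on short paths from $T$. It has at most $K$ elements, lies in $[-2^{n_i},2^{n_i}]$, and is determined by $M_0,\dots,M_{i-1}$. So in expectation at most $\beta K$ of its elements are non-isolated modulo $M_i$.

Suppose $\xi$ collides. Take the least $i\ge1$ for which $\Gamma_i(\xi)$ meets $\Gamma_i(\eta)$ for some other $\eta\in T$. There are then $\nu,\nu'\in L_i$, on short paths from $\xi$ and $\eta$ respectively, that are congruent modulo $M_i$.

By minimality of $i$, the residue $\nu\bmod M_{i-1}$ is reached by short paths from no element of $T$ except $\xi$. Hence $\nu\ne\nu'$, and the pair $(i,\nu)$ determines $\xi$. The expectation in (5) is therefore at most $R\beta K=2s\zeta$.

**Interference.** Assume $v\neq0$, and let $S$ be any set of $s$ frequencies. Split the other frequencies, in decreasing order of $|v_\eta|$, into blocks $T_1,T_2,\dots$ of size $s$. The last block may be smaller.

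Call $\xi\in S$ *clean* if it does not collide in $S\cup T_1$. Clean frequencies have distinct buckets $h(\xi)$. So for each $\eta$ the sum
$$\sum_{\xi\text{ clean},\ \xi\ne\eta}A_h(h(\xi),\eta)$$
is at most 1. It is at most $\zeta$ unless a short path from $\eta$ ends in one of these buckets. That cannot happen for $\eta\in S\cup T_1$. For $\eta\in T_i$ with $i\ge2$, it requires $\eta$ to collide in $S\cup T_i$.

Since $|v_\eta|\le\|v_{T_{i-1}}\|_1/s$ on $T_i$, (5) gives
$$\mathbb E_h\sum_{\xi\text{ clean}}I_h(\xi)\le\zeta\|v\|_1+\sum_{i\ge2}2s\zeta\,\frac{\|v_{T_{i-1}}\|_1}s\le3\zeta\|v\|_1 .$$
Now choose $\xi\in S$ uniformly. By (5) and Markov's inequality,
$$\Pr_{\xi,h}\big[I_h(\xi)>\gamma\|v\|_1/s\big]\le2\zeta+3\zeta/\gamma\le\tfrac15 .$$
Thus every set of $s$ frequencies contains one that satisfies (4). ∎

### 3.3 Product grids

For $1\le u\le 2k$, let $\mathcal G_u$ be the list of one-step chains $g=(N,q)$, where $q$ ranges over the first $\lceil40u\log N\rceil$ primes. For a pair $H=(h,g)\in\mathcal H_s\times\mathcal G_u$, set
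$$H(\xi)=(h(\xi),g(\xi)),\qquad A_H((b,b'),\eta)=A_h(b,\eta)A_g(b',\eta).$$
Define $I_H$ in the same way as $I_h$. There are at most $uQ$ pairs, and each has at most $suQ$ buckets.

**Lemma 8.** If $\xi$ satisfies (4), then $I_H(\xi)\le\gamma\|v\|_1/(su)$ for more than half of the pairs $H$.

*Proof.* Fix $\eta\ne\xi$. Let $\nu$ be a random lift of $\eta$ from $\mathbb Z_N$, and let $\nu_0$ be the main lift of $\xi$. The integer $\nu-\nu_0$ is nonzero. By (2), its expected number of prime factors is at most
$$\mathbb E\log(N+|\nu|)\le\log N+1+\sum_{j\ge0}\Pr[|\nu|>2^jN]\le\log N+3\le4\log N.$$
Hence $\mathbb E_gA_g(g(\xi),\eta)\le1/(10u)$, and so $\mathbb E_gI_{(h,g)}(\xi)\le I_h(\xi)/(10u)$. By (4) and Markov's inequality, the claimed bound fails with probability at most $1/4+1/10<1/2$. ∎

We need two computational facts about a pair $H$.

**Bucket values.** Let $f$ be the signal with coefficients $v$. For a shift $t$ define
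$$Y_{H,t}(\mathbf b)=\sum_\eta A_H(\mathbf b,\eta)\,v_\eta\,e(\eta t/N).$$
By (3),
$$\sum_{j,j'}\phi_{h,a}(j)\,\phi_{g,a'}(j')\,f_{t+j+j'}=\sum_{b,b'}Y_{H,t}(b,b')\,e\Big(\frac{ab}{M_r}+\frac{a'b'}q\Big).\tag{6}$$
So a two-dimensional FFT computes $Y_{H,t}$ in time $suQ$ from the values of $f$ on the grid $t+\Omega_h+\Omega_g$. This grid has at most $suQ$ points. If each sample has error at most $\tau$, so does each bucket value, since we use only convex combinations and a normalized DFT.

**Diagonal weights.** Let $\alpha_h(\xi)$ be the total probability of the short paths from $\xi$ to $h(\xi)$, and put $\alpha_H=\alpha_h\alpha_g$. Enumerating the short paths computes $H(\xi)$ and $\alpha_H(\xi)$ in time $Q$. The path of main lifts is short, and $2\zeta\le\gamma$, so
$$\mu\le\alpha_H(\xi)\le A_H(H(\xi),\xi)\le\alpha_H(\xi)+\gamma.\tag{7}$$

## 4. Fast subtraction

To iterate, we must evaluate a $k$-sparse approximation on these grids. Direct evaluation would take quadratic time. We instead use a transposed form of the multimodular method of Kedlaya and Umans [11]. Its use over $\mathbb C$ is developed in [6].

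**Lemma 9.** Let $H=(h,g)$ be a pair as above with $su\le2k$. Given a $k$-sparse $z$, a shift $t$ and an integer $L\ge1$, one can compute $\sum_\xi z_\xi e(\xi j/N)$ for all $j\in t+\Omega_h+\Omega_g$, with error at most $2^{-L}\|z\|_1$, in time $kQL^{O(1)}$.

*Proof.* If $L>k$, direct evaluation is fast enough. So assume $L\le k$ and $z\ne0$. Put $B=2^{\lceil\sqrt\kappa\rceil}$.

**Covering the grid by progressions.** Expand $a_r\in[0,M_r)$ in base $B$, using $O(\sqrt\kappa)$ digits. Suppose inductively that $a_i=\sum_jn_jG_j$, where the integers $G_j$ depend only on $h$ and $i$, and the integers $n_j\ge0$ have sum at most $V$. Both possible values of $a_{i-1}$ have the form
$$\sum_jn_j\lfloor G_jM_{i-1}/M_i\rfloor+n',\qquad0\le n'\le V+1.$$
So each step adds one generator, namely 1, and at most doubles $V+1$. The added coefficients together take at most $(2^R\kappa B)^{O(R)}\le Q$ values.

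The same argument applies to $g$. Hence $t+\Omega_h+\Omega_g$ is covered by $Q$ explicit translates of a progression
$$\Big\{\sum_{j=1}^dn_jG_j:0\le n_j<B\Big\},\qquad d=O(\sqrt\kappa),\quad B^d\le B^2M_rq\le kQ.$$
A translation only multiplies the $z_\xi$ by phases. It therefore suffices to compute
$$\Phi(n)=\sum_\xi z_\xi\prod_{j=1}^d\omega_{\xi j}^{\,n_j},\qquad\omega_{\xi j}=e(\xi G_j/N),$$
for all $n\in\{0,\dots,B-1\}^d$.

**Reduction to small fields.** Normalize $\|z\|_1=1$. Round each $z_\xi$ and $\omega_{\xi j}$ to $L'=L+O(\kappa)$ binary places. This changes $\Phi(n)$ by $O(kdB2^{-L'})\le2^{-L}$.

Multiply all inputs by $2^{L'}$, which multiplies $\Phi(n)$ by a known power of two. We now need an exact computation in $\mathbb Z[i]$ whose outputs have $X=O(dBL')$ bits. Since $L\le k$, we have $\log X=O(\kappa)$.

The product of the primes up to $y$ is $2^{\Omega(y)}$ for large $y$, and the same holds for the primes congruent to 1 modulo 4. By Chinese remaindering, it suffices to compute $\Phi$ modulo each prime $q_1=O(X)$.

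For each $q_1$, reduce the real and imaginary parts of the inputs into $[0,q_1)$, and compute the resulting sums exactly in $\mathbb Z[i]$. These sums have $O(dB\log q_1+\log k)=O(B\kappa^2)$ bits. So it suffices to compute them modulo each prime $q_2=O(B\kappa^2)$ with $q_2\equiv1\pmod4$. For such a prime, $\mathbb Z[i]/(q_2)\cong\mathbb F_{q_2}\times\mathbb F_{q_2}$.

**Computation in a small field.** Form the table on $\mathbb F_{q_2}^d$ whose entry at a point is the sum of the $z_\xi$ for which $(\omega_{\xi1},\dots,\omega_{\xi d})$ is that point. Apply the matrix $(\omega^n)_{0\le n<B,\ \omega\in\mathbb F_{q_2}}$, with $0^0=1$, along each axis. This yields every $\Phi(n)$ in
$$O(kd)+d\cdot O(B\kappa^2)^{d+1}\le kQ$$
operations, because $\kappa^{O(d)}\le Q$.

There are at most $QL$ pairs $(q_1,q_2)$. The reductions and reconstructions cost $QL^{O(1)}$ per input or output value. ∎

## 5. Recovery

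Let $s_*$ be the least power of two that is at least $k$. The *scales* are $s=1,2,4,\dots,s_*$. At scale $s$ we use the pairs in $\mathcal H_s\times\mathcal G_u$, where
$$u=(2k/s)^{1-1/p}.$$
Thus $u\ge1$ and $su^2\le2k$. We use the shifts $\mathcal T=\{0,1,2,4,\dots,2^{\lceil\log N\rceil}\}$.

Define $\Omega$ as the union modulo $N$ of the grids $t+\Omega_h+\Omega_g$, over all scales, pairs and shifts, for $p=2$. It contains the grids for every smaller $p$, since the lists $\mathcal G_u$ are nested. Each scale contributes at most $su^2Q\le kQ$ points. So $|\Omega|\le kQ$, and $\Omega$ can be listed in time $kQ$.

### 5.1 Locating a dominant frequency

The following step is standard; see, for example, [12].

**Lemma 10.** There is a $\mathrm{polylog}\,N$-time procedure that takes numbers $(Y_t)_{t\in\mathcal T}$ and returns at most one frequency. It returns $\xi$ whenever there is a $y\neq0$ with $|Y_t-y\,e(\xi t/N)|\le|y|/5$ for all $t\in\mathcal T$.

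*Proof.* The argument of $Y_t/Y_0$ determines $t\xi/N$ modulo 1 to within $1/8$. For $t=1$, this confines $\xi/N$ to an arc of length $1/4$.

Suppose we know an arc of length $1/(4t)$ containing $\xi/N$. The value at $2t$ confines $\xi/N$ to arcs of length $1/(8t)$, separated by gaps of length $3/(8t)$. Exactly one of them meets the current arc, and we keep it. The final arc is shorter than $1/N$, so it determines $\xi$. If any step fails, the procedure returns nothing. ∎

### 5.2 Estimating a residual

Write $\|v\|_*=\|v\|_p+k^{1/p-1}\|v\|_1$. The next proposition plays the role of the support identification property of [5].

**Proposition 11.** Let $z$ be $k$-sparse and let $L\ge1$ be an integer. Put
$$v=c-z,\qquad\tau=2^{-L}\|z\|_1,\qquad E=(7\gamma\|v\|_*+10k\tau)/\mu.$$
From $z$ and $x|_\Omega$ one can compute, in time $k^{2-1/p}QL^{O(1)}$, a $kQ$-sparse vector $v'$ such that
$$\|(v'-v)_T\|_p\le49\kappa E\qquad\text{whenever }|T|\le k.$$

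*Proof.* At each scale $s$, do the following.

1. For every pair $H$ and shift $t$, compute $Y_{H,t}$ for the residual $v$ to within $\tau$, using Lemma 9 and (6).
2. Apply Lemma 10 to every bucket of every pair. Call the returned frequencies *candidates*.
3. For each candidate $\xi$, let $v^{(s)}_\xi$ be the median over $H$ of the computed values $Y_{H,0}(H(\xi))/\alpha_H(\xi)$. Take medians of real and imaginary parts separately. Set all other entries of $v^{(s)}$ to zero.

Let $\operatorname{trim}_j$ set the $j$ entries of largest modulus to zero. The output is
$$v'=v^{(1)}+\sum_{\text{scales }s<s_*}\operatorname{trim}_{6s}\big(v^{(2s)}-v^{(s)}\big).$$

**Time.** Step 1 costs $kuQL^{O(1)}$. Step 2 takes time $su^2Q\le kQ$ and produces at most $kQ$ candidates. Step 3 costs $uQ$ per candidate. Finally, $u\le(2k)^{1-1/p}$, and there are at most $\kappa+1$ scales.

**Error at one scale.** Put $E_s=\gamma\|v\|_*s^{-1/p}+\tau$, and note that $\|v\|_1/(su)\le\|v\|_*s^{-1/p}$. Let $\xi$ satisfy (4). By Lemma 8, for more than half of the pairs $H$, the computed values satisfy
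$$\big|Y_{H,t}(H(\xi))-A_H(H(\xi),\xi)\,v_\xi\,e(\xi t/N)\big|\le E_s\qquad\text{for all }t\in\mathcal T.$$

If $\xi$ is not a candidate, then Lemma 10 and (7) force $|v_\xi|\le5E_s/\mu$. If $\xi$ is a candidate, then by (7) more than half of the estimates in step 3 are within $(E_s+\gamma|v_\xi|)/\mu$ of $v_\xi$. The median is then within $\sqrt2$ times that distance. In both cases,
$$|v^{(s)}_\xi-v_\xi|\le(5E_s+2\gamma|v_\xi|)/\mu.$$

At most $s-1$ frequencies violate (4), and at most $s-1$ have $|v_\xi|>\|v\|_ps^{-1/p}$. For all the others the error is at most $Es^{-1/p}$, since $s^{1/p}\le2k$. So we can write
$$v^{(s)}-v=a_s+b_s,\qquad\|a_s\|_\infty\le Es^{-1/p},\qquad|\operatorname{supp}b_s|\le2(s-1).$$
In particular, $b_1=0$.

**Combining the scales.** The vector $v^{(2s)}-v^{(s)}$ agrees with $a_{2s}-a_s$ outside at most $6s$ coordinates. So at most $6s$ of its entries exceed $2Es^{-1/p}$ in modulus, and after trimming none does.

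The trimmed vector therefore differs from $a_{2s}-a_s$ in at most $12s$ coordinates, by at most $4Es^{-1/p}$ in each. Their $\ell_p$ distance is at most $48E$. The sum over scales telescopes, giving
$$\|v'-v-a_{s_*}\|_p\le48\kappa E.$$
On any set of at most $k\le s_*$ coordinates, $a_{s_*}$ has $\ell_p$ norm at most $E$. ∎

### 5.3 Proof of Theorem 1

Start with $z=0$. In each round, compute $v'$ by Proposition 11, and replace $z$ by the vector $z'$ that keeps the $k$ largest entries of $z+v'$.

Write $z+v'=c+f$, so that $f=v'-v$. Let $T$ and $S$ index the $k$ largest entries of $c+f$ and of $c$, respectively. Match $S\setminus T$ bijectively with $T\setminus S$. If $\xi\in S\setminus T$ is matched to $\eta$, then $|c_\xi+f_\xi|\le|c_\eta+f_\eta|$, and hence
$$|c_\xi|\le|c_\eta|+|f_\xi|+|f_\eta|.$$
By the triangle inequality, for $p'\in\{1,p\}$,
$$\|c-z'\|_{p'}\le\|f_T\|_{p'}+\|c_{T^c}\|_{p'}\le\sigma_k(c)_{p'}+3\max_{|T'|\le k}\|f_{T'}\|_{p'} .$$

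Put $D=147\kappa E$. Proposition 11 and Hölder's inequality give
$$\|c-z'\|_p\le\sigma_k(c)_p+D,\qquad k^{1/p-1}\|c-z'\|_1\le k^{1/p-1}\sigma_k(c)_1+D.\tag{8}$$

Since $\gamma=\mu/\kappa^2$ and $\|z\|_1\le\|c\|_1+k\|v\|_*$,
$$D\le\frac{1029}{\kappa}\|v\|_*+\frac{1470\,\kappa k}{\mu}\,2^{-L}\big(\|c\|_1+k\|v\|_*\big).$$
Taking $\kappa_0\ge16\cdot1029/\varepsilon$ and a suitable $L=O(\log(N/\delta))$, we obtain
$$D\le\frac\varepsilon8\|c-z\|_*+\frac\delta8\|c\|_1.\tag{9}$$

Let $\Sigma=\sigma_k(c)_p+k^{1/p-1}\sigma_k(c)_1$. Adding the two inequalities in (8) and using (9) gives
$$\|c-z'\|_*\le\Sigma+\tfrac14\|c-z\|_*+\tfrac\delta4\|c\|_1.$$
Initially $\|c-z\|_*\le2\|c\|_1$. So after $O(\log(1/\delta))$ rounds we have $\|c-z\|_*\le2\Sigma+\delta\|c\|_1$. By (8) and (9), one more round gives
$$\|c-z'\|_p\le\sigma_k(c)_p+\varepsilon\Sigma+\delta\|c\|_1,$$
which is the claimed bound.

Every round reads only $x|_\Omega$ and takes time $k^{2-1/p}QL^{O(1)}$. The total time is therefore $k^{2-1/p}Q\log^{O(1)}(1/\delta)$. ∎

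## References

1. R. Berinde, A. Gilbert, P. Indyk, H. Karloff, M. Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. Allerton, 2008.
2. J. Bourgain, S. Dilworth, K. Ford, S. Konyagin, D. Kutzarova. Explicit constructions of RIP matrices and related problems. *Duke Math. J.*, 2011.
3. E. Candès, T. Tao. Near-optimal signal recovery from random projections: universal encoding strategies? *IEEE Trans. Inform. Theory*, 2006.
4. M. Cheraghchi, P. Indyk. Nearly optimal deterministic algorithm for sparse Walsh–Hadamard transform. *ACM Trans. Algorithms*, 2017. arXiv:1504.07648.
5. B. Choi, M. Iwen, T. Volkmer. Sparse harmonic transforms II: best $s$-term approximation guarantees for bounded orthonormal product bases in sublinear-time. arXiv, 2019.
6. S. Ghosh, P. Harsha, S. Herdade, M. Kumar, R. Saptharishi. Fast numerical multivariate multipoint evaluation. FOCS, 2023.
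7. A. Gilbert, M. Strauss, J. Tropp, R. Vershynin. One sketch for all: fast algorithms for compressed sensing. STOC, 2007.
8. H. Hassanieh, P. Indyk, D. Katabi, E. Price. Nearly optimal sparse Fourier transform. STOC, 2012.
9. I. Haviv, O. Regev. The restricted isometry property of subsampled Fourier matrices. SODA, 2016.
10. M. Iwen. Combinatorial sublinear-time Fourier algorithms. *Found. Comput. Math.*, 2010; and Improved approximation guarantees for sublinear-time Fourier algorithms. *Appl. Comput. Harmon. Anal.*, 2013.
11. K. Kedlaya, C. Umans. Fast polynomial factorization and modular composition. *SIAM J. Comput.*, 2011.
12. Y. Li, V. Nakos. Deterministic sparse Fourier transform with an $\ell_\infty$ guarantee. ICALP, 2020. arXiv:1903.00995.
13. S. Merhi, R. Zhang, M. Iwen, A. Christlieb. A new class of fully discrete sparse Fourier transforms: faster stable implementations with guarantees. *J. Fourier Anal. Appl.*, 2019.
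14. N. Nisan, A. Wigderson. Hardness vs randomness. *J. Comput. System Sci.*, 1994.
15. R. Raz, O. Reingold, S. Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. *J. Comput. System Sci.*, 2002.
16. A. Ta-Shma, C. Umans, D. Zuckerman. Lossless condensers, unbalanced expanders, and extractors. *Combinatorica*, 2007.
17. L. Trevisan. Extractors and pseudorandom generators. *J. ACM*, 2001.
18. Explicit restricted isometries with $k=m^{2/3-o(1)}$. arXiv:2611.14475, 2026.
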